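\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[OT2,T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}

\begin{document}

\title[The average order of Tate--Shafarevich groups]
{The average order of Tate--Shafarevich groups of quadratic twists}
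\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with complex multiplication and with no rational point of order $2$. We prove that the orders of the Tate--Shafarevich groups of the quadratic twists $E_n$ of analytic rank zero with $|n|\le X$ add up to $(c_E+o(1))X^{3/2}(\log X)^{-3/8}$, as conjectured by Delaunay. For an arbitrary elliptic curve over $\Q$ we consider the Birch--Swinnerton-Dyer value of $|\Sha|\cdot\mathrm{Reg}$. We obtain an asymptotic formula for its sum over the twists of rank one, and the order of magnitude of its sum over the twists of rank zero. The main new tool is a quadratic large sieve for sifted integers.
\end{abstract}

\maketitle

\section{Introduction}

The mean value of the class number of imaginary quadratic fields, and of the class number times the regulator of real quadratic fields, are classical. The corresponding question for elliptic curves was raised by Delaunay \cite{De}. Let $E/\Q$ be an elliptic curve and let $E_n$ be its twist by a square-free integer $n$. Delaunay conjectured that the average of $|\Sha(E_n)|$ over the twists of rank zero with $|n|\le X$ is asymptotic to a constant times $X^{1/2}(\log X)^{t_E}$. The exponent $t_E$ depends on the $2$-torsion, and equals $-3/8$ when $\Q(E[2])$ has Galois group $S_3$. Delaunay and Roblot \cite{DR} gave parallel heuristics in rank one.

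There is extensive numerical evidence for the conjecture \cite{DS}. Radziwi\l\l{} and Soundararajan \cite{RS} proved a one-sided central limit theorem for the logarithm of the analytic order of $\Sha(E_n)$, and large values were studied by Hua \cite{Hua}. As far as we know, the conjectured asymptotic formula has not been established for any curve.

For an elliptic curve $A/\Q$ of analytic rank $r\le1$, put
\[
 S(A)=\frac{L^{(r)}(A,1)\,|A(\Q)_{\mathrm{tors}}|^2}{\Omega(A)\prod_pc_p(A)},
\]
where $\Omega(A)$ is the real period and the $c_p(A)$ are the Tamagawa numbers. The Birch--Swinnerton-Dyer formula states that $S(A)=|\Sha(A)|\,\mathrm{Reg}(A)$. The mean value of $L^{(r)}(E_n,1)$ has been known since \cite{BFH,Iw,MM}. The difficulty lies in the Tamagawa numbers. For an odd prime $p\mid n$ of good reduction we have $c_p(E_n)=1/\alpha(p)$, where
\[
 \alpha(p)=|E(\mathbb{F}_p)[2]|^{-1}\in\{1,\tfrac12,\tfrac14\}.
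\]
So every prime factor of $n$ matters, including the largest, and one meets the parity problem of sieve theory. Our main result is the following.

\begin{theorem}\label{thm1}
Let $E/\Q$ have complex multiplication and no rational point of order $2$. There is a constant $c_E>0$ such that, as $X\to\infty$,
\[
 \sumf_{\substack{|n|\le X\\ L(E_n,1)\ne0}}|\Sha(E_n)|\sim c_E\,\frac{X^{3/2}}{(\log X)^{3/8}},
\]
where $\sum^\flat$ denotes a sum over square-free integers.
\end{theorem}

This applies to $y^2=x^3+k$ whenever $k$ is not a cube, and to all curves with complex multiplication by an order of discriminant $-11$, $-19$, $-27$, $-43$, $-67$ or $-163$.

For a general curve, let $\M$ denote the mean value over the primes, and put
\[
 a_E=\M(\alpha),\qquad b_E=\M\Big(\frac\alpha2\log\frac\alpha2\Big),\qquad
 \kappa_E=1-\frac{a_E}2+b_E.
\]
The Chebotarev density theorem gives the following values.
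\[
\begin{array}{c|cccc}
 \mathrm{Gal}(\Q(E[2])/\Q)&1&C_2&C_3&S_3\\ \hline
 a_E&1/4&3/8&3/4&5/8\\
 \kappa_E&0.615\ldots&0.509\ldots&0.307\ldots&0.355\ldots
\end{array}
\]

\begin{theorem}\label{thm2}
For every elliptic curve $E/\Q$ there is a constant $c_E'>0$ such that
\[
 \sumf_{\substack{|n|\le X\\ \operatorname{ord}_{s=1}L(E_n,s)=1}}S(E_n)\sim c'_E\,X^{3/2}(\log X)^{a_E}.
\]
Moreover, for large $X$ we have
\[
 \sumf_{\substack{|n|\le X\\ L(E_n,1)\neq0}}S(E_n)\asymp X^{3/2}(\log X)^{a_E-1}.
\]
\end{theorem}

\begin{remark}
The proofs treat each sign of $n$ and each residue class to a fixed modulus separately, so they also cover the subfamilies defined by local conditions in \cite{De,DR}. In Theorem \ref{thm1} we use the Birch--Swinnerton-Dyer formula for CM curves of analytic rank zero, proved by Burungale and Flach \cite{BF}. The formula for all curves of analytic rank at most one is the subject of the recent preprint \cite{OA}, which we do not use.
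\end{remark}

Both theorems follow from a weighted first moment of central values. Let $N$ be the conductor of $E$, and write $L(E,s+\frac12)=\sum\lambda(m)m^{-s}$. Fix an integer $q$ divisible by $8$ and by every prime factor of $N$. For $d>0$ coprime to $q$, put
\[
 L(s,d)=\sum_{m\ge1}\leg md\frac{\lambda(m)}{m^s}.
\]
If $d$ is square-free, this is the $L$-function of $E_{d^*}$, where $d^*=(-1)^{(d-1)/2}d$. Its root number is that of $E$ times $(\frac{-N}d)$, and so depends only on the square class of $d$ modulo $q$.

Fix a reduced class $a_0$ modulo $q$, with root number $(-1)^r$ where $r\in\{0,1\}$. Let $\cD$ be the set of square-free positive $d\equiv a_0\pmod q$, and put $L(d)=L^{(r)}(\frac12,d)$. We extend $\alpha$ multiplicatively to square-free integers coprime to $q$. Let $\Phi\neq0$ be a fixed smooth nonnegative function with compact support in $(0,\infty)$. Finally, put
\[
 \delta=1-2/\pi\ \text{ if $E$ has complex multiplication},\qquad \delta=0\ \text{ otherwise}.
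\]

\begin{theorem}\label{thm3}
If $\kappa_E<r+\delta$, then there is a constant $c=c(E,q,a_0)>0$ such that
\[
 \sum_{d\in\cD}\alpha(d)L(d)\Phi\Big(\frac dX\Big)\sim c\,X(\log X)^{r+a_E-1}\int_0^\infty\Phi(x)\dd x .
\]
If $r=0$, then for every $E$ the left hand side is $\asymp X(\log X)^{a_E-1}$ for large $X$.
\end{theorem}

\begin{remark}
We do not obtain the asymptotic formula in rank zero for the remaining curves. For CM curves with a rational point of order $2$ we have $\kappa_E>\delta$. For curves without CM, the Sato--Tate law would permit $\delta=1-8/(3\pi)=0.151\ldots$, which is smaller than every value of $\kappa_E$.
\end{remark}

\begin{remark}
Munshi \cite{Mu} and Huang--Wei \cite{HW} evaluated first moments of central derivatives with weights of divisor type, which can be opened and treated by Poisson summation. Our weight has no such structure. The number $\delta$ measures how small $|\lambda(m)|$ is on average. A saving of this kind was already used by Murty and Murty \cite{MM}.
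\end{remark}

To prove Theorem \ref{thm3} we factor $d$ into two parts of size at least $X^\eta$. The resulting bilinear forms must be estimated almost without loss, and with the weight $|\lambda|$ retained. For this we prove the following inequality. For a sequence $(a_d)$ we write $\|a\|^2=\sum|a_d|^2$ and $A(k)=\sum_da_d(\frac kd)$. The least and the greatest prime factor of $k$ are $P^-(k)$ and $P^+(k)$.

\begin{theorem}\label{thm4}
Let $0<\vartheta<1$. There is a constant $C$ such that, for $K\ge16$, $2\le y\le K$, and every complex sequence $(a_d)$ supported on odd square-free $d\le K^\vartheta$,
\[
 \sumf_{\substack{1\le k\le K\\ P^-(k)>y}}|A(k)|^2\ll_\vartheta\frac{K(\log\log K)^C}{\log y}\,\|a\|^2 .
\]
\end{theorem}

For $\vartheta<1/2$ this follows from the P\'olya--Vinogradov inequality and a sieve, but we need $\vartheta$ close to $1$. Heath-Brown \cite{HB} gives the bound $K^{1+\eps}\|a\|^2$. See \cite{Liu,QLS} for recent work on the factor $K^\eps$ in dyadic ranges, and Wilson \cite{Wi} for an earlier insertion of sieve weights into the quadratic large sieve. We use both Heath-Brown's theorem and his idea of iterating duality and Poisson summation.

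In \S\ref{s2} we collect preliminary results. In \S\ref{s3} we deduce Theorem \ref{thm3} from Theorem \ref{thm4}, and in \S\ref{s4} we derive Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm4} is proved in \S\ref{s5}, independently of \S\S\ref{s3}--\ref{s4}.

\section{Notation and preliminary results}\label{s2}

From now on $\sum^\flat$ runs over positive square-free integers. We write $\cL=\log X$, and $k\sim K$ means $K\le k<2K$. The functions $\omega$ and $\tau$ count prime factors and divisors. Implied constants may depend on $E,q,\Phi$, and on fixed parameters such as $\eps,\eta,\vartheta$.

For $p\nmid q$ and $x=p^{-1-2s}$, put
\[
 g_s(p)=1+x-\frac{\lambda(p)^2x}{1+x},\qquad h_s(p)=\frac1{1+x},
\]
and let $g_s(d)=\prod_{p\mid d}g_s(p)$ and $h_s(k)=\prod_{p\mid k}h_s(p)$. For $\Re s\ge0$ both local factors are $1+O(1/p)$. Since $|\lambda(p)|\le2$, we have $g_0(p)>0$. Let $\gamma(s)=2\Gamma(1+s)(\sqrt N/2\pi)^s$. A comparison of Euler factors gives, for all $d$ coprime to $q$ and $\Re s>1/2$,
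\begin{equation}\label{euler}
 \gamma(s)L(\tfrac12+s,d)=Z_d(s)g_s(d)\sumf_{(k,q)=1}\frac{\lambda(k)h_s(k)}{k^{1/2+s}}\leg kd,
\end{equation}
where
\[
 Z_d(s)=\gamma(s)\,\frac{L^{(q)}(1+2s,\sym^2E)}{\zeta^{(q)}(2+4s)}\prod_{p\mid q}L_p(\tfrac12+s,d).
\]
The superscript $(q)$ means that the Euler factors at $p\mid q$ are omitted. The function $Z_d$ depends only on the square class of $d$ modulo $q$. It is holomorphic for $\Re s\ge-1/5$, it decays exponentially on vertical lines, and $Z_d(0)>0$.

For square-free $d_1,d_2,k$ coprime to $q$, and $T>0$, define
\[
 F_k(d_1,d_2;T)=\frac{\lambda(k)}{\sqrt k}\leg k{d_1d_2}\frac1{2\pi i}\int_{(1)}
 Z_{d_1d_2}(s)g_s(d_1)g_s(d_2)h_s(k)\Big(\frac{Td_1d_2}k\Big)^s\frac{\dd s}{s^{r+1}},
\]
and let $F=\sum_kF_k$. If $(d_1,d_2)=1$, these depend only on $d=d_1d_2$, and we write $F_k(d;T)$ and $F(d;T)$. We omit $T$ when $T=1$.

\begin{lemma}[Approximate functional equation]\label{afe}
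Let $d$ be square-free and coprime to $q$, with root number $(-1)^r$. Then $L(d)\ge0$ and
\begin{equation}\label{fe}
 F(d;T)+F(d;1/T)=2L(d).
\end{equation}
In particular $L(d)=F(d)$. Moreover
\begin{equation}\label{F1}
 F_1(d)=Z_d(0)g_0(d)\big(\log d+O(\log\log 3d)\big)^r+O(d^{-1/6}).
\end{equation}
\end{lemma}

\begin{proof}
For $r=0$ the nonnegativity is in \cite{Guo}. For $r=1$ it follows from this and the Gross--Zagier formula \cite{GZ}, applied over a Heegner field for which the complementary central value is nonzero \cite{BFH}.

By \eqref{euler}, $F(d;T)=\frac1{2\pi i}\int_{(1)}\Lambda(s)T^ss^{-r-1}\dd s$, where $\Lambda(s)=\gamma(s)d^sL(\frac12+s,d)$ satisfies $\Lambda(-s)=(-1)^r\Lambda(s)$. Moving the line to $\Re s=-1$ gives \eqref{fe}. Moving the line in $F_1(d)$ to $\Re s=-1/5$ gives \eqref{F1}, because the logarithmic derivative of $g_s(p)$ at $s=0$ is $O(p^{-1}\log p)$.
\end{proof}

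\begin{lemma}[Quadratic large sieve]\label{hb}
If $(a_d)$ is supported on odd square-free $d\le D$, then
\[
 \sumf_{k\le K}|A(k)|^2\ll(KD)^\eps\sum_d(K+d)|a_d|^2 .
\]
For $\sigma\ge1/2$ we have $\sum^\flat_{d\le D,\,(d,q)=1}|L(\sigma+it,d)|^2\ll D^{1+\eps}(1+|t|)^2$.
\end{lemma}

\begin{proof}
Apply \cite[Theorem 1]{HB} to dyadic ranges of $d$. The second bound is the standard consequence of the first and the approximate functional equation.
\end{proof}

\begin{lemma}\label{primes}
(i) We have $\sum_{p\le x}|\lambda(p)|/p\le(1-\delta+o(1))\log\log x$.

(ii) Let $B>0$, and let $\chi$ be a Dirichlet character of modulus at most $(\log x)^B$ which is ramified at some prime not dividing $q$. For each value $c$ of $\alpha$ we have
\[
 \sum_{p\le x,\ \alpha(p)=c}\chi(p)\ll_B x(\log x)^{-B}.
\]
\end{lemma}

\begin{proof}
For $\delta=0$, (i) follows from Rankin--Selberg theory and Cauchy's inequality. In the CM case $\lambda(p)=0$ at inert primes, while $\lambda(p)=2\cos\theta_p$ at split primes, with $\theta_p$ uniformly distributed by Hecke's theorem. So $|\lambda(p)|$ has mean $2/\pi$.

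In (ii), expand the condition $\alpha(p)=c$ in the irreducible characters of $\mathrm{Gal}(\Q(E[2])/\Q)$, which are monomial. This leads to sums over primes of finite order Hecke characters of $\Q$ or of a fixed quadratic field. These characters are nontrivial, since $\Q(E[2])$ is unramified outside $q$. Now apply the Siegel--Walfisz theorem for number fields \cite{Go}.
\end{proof}

\begin{lemma}\label{weights}
Suppose that Theorem \ref{thm4} holds for the exponent $\vartheta'$, and let $0<\vartheta''<\vartheta'$. There is a constant $H$ with the following property. If $K$ is large, $B\ge2$, $z=K^{1/u}\in[2,K]$, and $(a_d)$ is supported on odd square-free $d\le K^{\vartheta''}$, then
\[
 \sumf_{\substack{k\le K\\P^-(k)>z}}B^{\omega(k)}|A(k)|^2\ll\frac{K(\log\log K)^{C}}{\log z}(2u)^{O(B^H)}\|a\|^2.
\]
\end{lemma}

\begin{proof}
Take an integer $H\ge2$ with $\vartheta''\le(1-1/H)\vartheta'$. Let $v$ be the product of the $\lfloor\omega(k)/H\rfloor$ least prime factors of $k$. Then $v\le K^{1/H}$ and $B^{\omega(k)}\le B^{H+H\omega(v)}$. For each $v$ apply Theorem \ref{thm4} to the sum over $k/v$, with coefficients $a_d(\frac vd)$ and $y=\min(z,\sqrt K)$. It remains to note that $\sum_vB^{H\omega(v)}/v\le\exp(B^H\sum_{z<p\le K}1/p)$.
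\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{s3}

\subsection{The sum over multiples of an integer}

The first lemma is a variant of the first moment estimates in \cite{Iw,So,RS}. We include a proof which covers both values of $r$.

\begin{lemma}\label{typeI}
For square-free $v\le X$ coprime to $q$ we have
\[
 \sum_{d\in\cD,\ v\mid d}\big(L(d)-F_1(d)\big)\Phi\Big(\frac dX\Big)\ll vX^{7/8+\eps}.
\]
\end{lemma}

\begin{proof}
Split the sum of $F_k(d)$ over $k>1$ by a smooth dyadic partition of unity $V(k/K)$. Moving the line of integration to the right shows that the pieces with $K>X^{1+\eps}$ are negligible. In the others we take $\Re s=\eps$, and may assume $|\Im s|\le X^\eps$. Detect the class of $d$ by characters $\psi$ modulo $q$. Write $d=vd'$ and
\[
 \mu^2(d')g_s(d')1_{(d',v)=1}=\sum_{bn=d'}f(b).
\]
The multiplicative function $f$ has $f(p)=g_s(p)-1$ and $f(p^2)=-g_s(p)$ for $p\nmid v$. It has $f(p)=-1$ for $p\mid v$, and vanishes at all other prime powers. With $\Phi_s(x)=x^s\Phi(x)$, it suffices to bound $\sum_{(b,q)=1}|f(b)U(b)|$, where
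\[
 U(b)=\sum_n\psi(n)\Phi_s\Big(\frac{vbn}X\Big)\sumf_{(k,q)=1}\frac{\lambda(k)h_s(k)}{k^{1/2+s}}\leg k{vbn}V\Big(\frac kK\Big).
\]
For any character $\chi$ of modulus $X^{O(1)}$, the series $\sum^\flat_k\lambda(k)h_s(k)\chi(k)k^{-u}$ is the $L$-function of $E\otimes\chi$ times a factor which is holomorphic and $O(X^\eps)$ for $\Re u\ge\frac12+\eps$. We use this, with Mellin inversion, in two ways.

Let $b_0$ be the square-free part of $b$, and write $n=n_0n_1^2$ with $n_0$ square-free. For fixed $n_1$, the square-free parts of the numbers $vbn$ are distinct and $\ll Xb_0/(bn_1^2)$. Cauchy's inequality and Lemma \ref{hb} therefore give
\[
 U(b)\ll X^{1+\eps}\sqrt{b_0}/b.
\]

Alternatively, fix $k$ modulo $q$ and apply Poisson summation in $n$ modulo $qk$. Put $X'=X/(vb)$. The complete sum at the frequency $j$ is $(\frac jk)\sqrt k$ times a bounded function of $j$ and of $k$ modulo $q$. It vanishes at $j=0$ because $k>1$. The frequencies $|j|>J=X^\eps K/X'$ are negligible. For each remaining $j$ we estimate the sum over $k$ by the convexity bound. As $J\ll vbX^\eps$, we get
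\[
 U(b)\ll X^\eps X'K^{-1/2}J(Jvb)^{1/2}\ll vbX^{1/2+\eps}.
\]
We use the first bound for $b>X^{1/4}$ and the second for $b\le X^{1/4}$. Since $\sum_b|f(b)|\sqrt{b_0}\,b^{-1/2-\eps}\ll X^\eps$, the lemma follows.
\end{proof}

\begin{lemma}\label{sieve}
Uniformly for multiplicative functions $f$ with $0\le f\le1$,
\[
 \sum_{d\in\cD}f(d)L(d)\Phi\Big(\frac dX\Big)\ll X\cL^{r-1}\exp\Big(\sum_{p\le X}\frac{f(p)}p\Big).
\]
If $r=0$, $f=\alpha$ and $X$ is large, the two sides have the same order of magnitude.
\end{lemma}

\begin{proof}
By \eqref{F1}, for a large constant $C_0$ and large $X$ we have
\[
 w_d:=\big(L(d)-F_1(d)+C_0\cL^rg_0(d)\big)\Phi(d/X)\ge L(d)\Phi(d/X)\ge0 .
\]
Lemma \ref{typeI} and a standard evaluation of the mean of $g_0$ give
\begin{equation}\label{lod}
 \sum_{d\in\cD,\ v\mid d}w_d=M\prod_{p\mid v}\varrho(p)+O(vX^{7/8+\eps}),\qquad\varrho(p)=\frac{g_0(p)}{p+g_0(p)},
\end{equation}
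with $M\asymp X\cL^r$. By the fundamental lemma of the sieve there is a constant $\theta>0$ such that, for every set $\mathcal P$ of primes $p\le X^\theta$ not dividing $q$, the sum of $w_d$ over the $d$ with no prime factor in $\mathcal P$ is $\asymp M\prod_{p\in\mathcal P}(1-\varrho(p))$.

Put each such prime into $\mathcal P$ independently with probability $1-f(p)$, and take expectations. This gives
\[
 \sum_{d\in\cD}w_d\prod_{p\mid d,\ p\le X^\theta}f(p)\asymp M\prod_{p\le X^\theta,\ p\nmid q}\big(1-(1-f(p))\varrho(p)\big),
\]
and the upper bound follows. If $r=0$, then by \eqref{F1} the sequence $L(d)\Phi(d/X)$ itself satisfies \eqref{lod}. The lower bound follows, since $\alpha(p)\ge1/4$ and $d$ has $O(1)$ prime factors exceeding $X^\theta$.
\end{proof}

By the Chebotarev density theorem, this proves the last assertion of Theorem \ref{thm3}.

\subsection{The bilinear forms}

\begin{lemma}\label{lambda}
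If $\vartheta<1$ and $(a_d)$ is supported on odd square-free $d\le K^\vartheta$, then
\[
 \sumf_{k\le K,\ (k,q)=1}|\lambda(k)||A(k)|^2\ll K(\log K)^{-\delta+\eps}\|a\|^2 .
\]
\end{lemma}

\begin{proof}
Let $z=K^{1/(\log\log K)^2}$ and $\theta=(1-\vartheta)/4$. Write $k=k_1k_2$ with $P^+(k_1)\le z<P^-(k_2)$, and recall that $|\lambda(k)|\le2^{\omega(k)}$. By Theorem \ref{thm4} and Lemma \ref{weights}, the terms with $k_1\le K^\theta$ contribute
\[
 \ll\frac{K(\log\log K)^{O(1)}}{\log K}\|a\|^2\sumf_{P^+(k_1)\le z}\frac{|\lambda(k_1)|}{k_1},
\]
which is acceptable by Lemma \ref{primes}(i).

If $k_1>K^\theta$, then $k_1$ has a divisor $v\in(K^\theta,K^\theta z]$. Lemma \ref{weights}, with $2$ in place of $z$, bounds these terms by $K(\log K)^{O(1)}\|a\|^2\sum_v2^{\omega(v)}/v$. By Rankin's trick the sum over $v$ is $\ll K^{-\theta/\log z}(\log K)^{O(1)}$, which is smaller than any power of $1/\log K$.
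\end{proof}

\begin{lemma}\label{typeII}
Fix a small $\eta>0$. For $i=1,2$ let $a^{(i)}$ be supported on square-free integers $d_i\sim D_i$ coprime to $q$. Suppose that $D_i\ge X^{\eta/3}$ and $D_1D_2\asymp X'\le X$. Then for $0<T\le1$, $K_0\ge1$, and any class $a'$ modulo $q$,
\begin{multline*}
 \sum_{d_1d_2\equiv a'\ (q)}a^{(1)}_{d_1}a^{(2)}_{d_2}\Phi\Big(\frac{d_1d_2}{X'}\Big)\sum_{k\ge K_0}F_k(d_1,d_2;T)\\
 \ll\big(\cL^{-\delta+\eps}+\cL^3K_0^{-\eta/20}\big)\sqrt{X'}\,\|a^{(1)}\|\|a^{(2)}\|.
\end{multline*}
\end{lemma}

\begin{proof}
We first show that the character sums $A_1,A_2$ attached to any such sequences satisfy
\begin{equation}\label{block}
 \sumf_{\substack{k\sim K\\(k,q)=1}}\frac{|\lambda(k)|}{\sqrt k}|A_1(k)A_2(k)|
 \ll\Big(\frac{\sqrt K}{(\log KX)^{\delta-\eps}}+\frac{\sqrt{X'}}{K^{\eta/20}}\Big)\|a^{(1)}\|\|a^{(2)}\|.
\end{equation}
We apply Cauchy's inequality and distinguish three ranges. If $K\ge X'X^{-\eta/6}$, then $D_i\ll K^{1-\eta/12}$, and Lemma \ref{lambda} gives the first term. If $X^{\eta/7}\le K<X'X^{-\eta/6}$, Lemma \ref{hb} gives the factor
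\[
 X^\eps\big((K+D_1)(K+D_2)/K\big)^{1/2}\ll X^{\eps-\eta/14}\sqrt{X'}.
\]
If $K<X^{\eta/7}$, then $K^2\le D_i$, and the classical large sieve gives the factor $K^{\eps-1/2}\sqrt{X'}$. This proves \eqref{block}.

Now separate $d_1$ from $d_2$ by characters modulo $q$ and Mellin inversion of $\Phi$. For $k\sim K$ move the line of integration to $\Re s=\sigma=1/(1+\log^+(X'/K))$, where $\log^+=\max(\log,0)$. On this line $g_s(d_i)$ and $h_s(k)$ are $\ll(\log\cL)^{O(1)}$. So the terms $k\sim K$ contribute at most the right hand side of \eqref{block} times $(\log\cL)^{O(1)}\sigma^{-2}\min(1,X'/K)$. We conclude by summing over dyadic $K\ge K_0$.
\end{proof}

\subsection{The principal contribution}

Fix small $\eta,\eps>0$. Let $\beta(d)=\alpha(d)2^{-\omega(d)}$ for square-free $d$ coprime to $q$, and $\beta(d)=0$ otherwise. Then $\alpha=\beta*\beta$ on $\cD$. Let $\beta^\sharp$ be the restriction of $\beta$ to the integers with
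\[
 P^+(d)>X^\eta\qquad\text{and}\qquad\beta(d)\le\cL^{b_E+\eps},
\]
and put $\alpha^\sharp=\beta^\sharp*\beta^\sharp$. For $t>0$ we have, on $\cD$,
\[
 0\le\alpha-\alpha^\sharp\le2\beta*(\beta1_{P^+\le X^\eta})+2\cL^{-t(b_E+\eps)}\beta*\beta^{1+t}.
\]
Both convolutions are multiplicative with values in $[0,1]$ on $\cD$. Also $\M(\beta^{1+t})=\frac12a_E+tb_E+O(t^2)$. Taking $t$ small in terms of $\eps$, we deduce from Lemma \ref{sieve} that
\begin{equation}\label{discard}
 \sum_{d\in\cD}(\alpha-\alpha^\sharp)(d)L(d)\Phi\Big(\frac dX\Big)\ll\big(\eta^{a_E/2}+o(1)\big)X\cL^{r+a_E-1},
\end{equation}
with an implied constant independent of $\eta$. The same bound holds with $F_1(d)$ in place of $L(d)$, by \eqref{F1} and the usual upper bound for sums of nonnegative multiplicative functions.

For a character $\psi$ modulo $q$, the series $\sum^\flat\alpha(d)g_0(d)\psi(d)d^{-w}$ is a product of powers of Hecke $L$-functions and an Euler product which converges absolutely for $\Re w>1/2$. Its singularity at $w=1$ has order $\M(\alpha\psi)$. As $\alpha>0$, we have $\Re\M(\alpha\psi)<a_E$ unless $\psi$ is principal. By the Selberg--Delange method (see \cite{Se}) and \eqref{F1},
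\begin{equation}\label{main}
 \sum_{d\in\cD}\alpha(d)F_1(d)\Phi\Big(\frac dX\Big)\sim cX\cL^{r+a_E-1}\int_0^\infty\Phi(x)\dd x,
\end{equation}
where
\[
 c=\frac{Z_{a_0}(0)}{\varphi(q)\Gamma(a_E)}\lim_{w\to1^+}(w-1)^{a_E}\prod_{p\nmid q}\Big(1+\frac{\alpha(p)g_0(p)}{p^w}\Big)>0 .
\]
In the next subsection we prove
\begin{equation}\label{rest}
 \sum_{d\in\cD}\alpha^\sharp(d)\Phi\Big(\frac dX\Big)\sum_{k>1}F_k(d)\ll X\cL^{a_E-1+\kappa_E-\delta+3\eps}.
\end{equation}
Suppose that $\kappa_E<r+\delta$, and choose $\eps$ with $\kappa_E+3\eps<r+\delta$. Then Theorem \ref{thm3} follows from \eqref{discard}--\eqref{rest} on letting $X\to\infty$ and then $\eta\to0$.

\subsection{The contribution of the terms $k>1$}

Put $K_0=\cL^{80/\eta}$ and $Y=K_0^2\cL^{20}$.

First let $1<k<K_0$. Take $\Re s=1/\cL$, and detect the class of $d$ by characters $\psi$ modulo $q$. Open the convolution $\alpha^\sharp$, and write $d_1=pl$ with $p=P^+(d_1)>X^\eta$. At a cost $O(X^{1-\eta/2})$ we may drop the condition $p\nmid d_2$ and replace $g_s(p)$ by $1$. For fixed $l$ and $d_2$, the prime $p$ then runs over an interval, and $\beta^\sharp(pl)$ depends on $p$ only through $\alpha(p)$. The character $\psi(\cdot)(\frac k\cdot)$ is ramified at the primes dividing $k$. By Lemma \ref{primes}(ii) and partial summation, all these terms together contribute $O(X\cL^{-5})$.

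For the terms $k\ge K_0$ we must remove the condition $(d_1,d_2)=1$. With $e=(d_1,d_2)$ we have
\begin{equation}\label{cop}
 1_{e=1}=\sum_{l\mid e,\ l\le Y}\mu(l)-1_{e>Y}\sum_{l\mid e,\ l\le Y}\mu(l).
\end{equation}
In the first part we fix $l$, and apply Lemma \ref{typeII} to each of the $O(\cL)$ pairs of dyadic ranges. Here
\[
 \sum_{d\sim D_i,\ l\mid d}\beta^\sharp(d)^2\le\cL^{b_E+\eps}\sum_{d\le2D_i/l}\beta(d)\ll\frac{D_i}l\cL^{b_E+a_E/2-1+\eps}.
\]
So the first part is $\ll X\cL^{b_E+a_E/2-\delta+2\eps}\log Y$. This is within the bound \eqref{rest}, since $b_E+a_E/2=a_E-1+\kappa_E$.

In the second part of \eqref{cop} we fix $e>Y$. We claim that the pairs with $(d_1,d_2)=e$ contribute $O(\tau(e)^2K_0\cL^5X/e^2)$ if $e\le X^{\eta/2}$, and $O(X^{1+\eta/4}/e^2)$ otherwise. The sum over $e$ is then $O(X\cL^{-5})$, which completes the proof of \eqref{rest}.

Trivially $\sum_{k<K_0}F_k(d_1,d_2)\ll K_0\cL^3$, so in proving the claim we may work with the complete sum $F(d_1,d_2)$. Write $d_i=ed_i'$. Then $d'=d_1'd_2'$ is square-free and coprime to $e$. It lies in the square class of $a_0$, so its root number is $(-1)^r$. By \eqref{euler},
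\[
 F(d_1,d_2)=\frac1{2\pi i}\int_{(1)}\gamma(s)g_s(e)L(\tfrac12+s,e^2d')(e^2d')^s\frac{\dd s}{s^{r+1}} .
\]
For $e>X^{\eta/2}$ we move the line close to $\Re s=0$, and the claim follows from Lemma \ref{hb}. For $e\le X^{\eta/2}$ we expand $g_s(e)$ and the Euler factors at the primes dividing $e$. This gives
\[
 F(d_1,d_2)=\sum_{\ell\mid e^\infty}c_e(\ell)\leg\ell{d'}F\Big(d';\frac{e^2}\ell\Big),\qquad\sum_\ell|c_e(\ell)|\ll\tau(e).
\]
When $T=e^2/\ell>1$, we use \eqref{fe} to replace $F(d';T)$ by $2F(d')-F(d';1/T)$. Now detect $(d_1',d_2')=1$ by M\"obius inversion, and apply Lemma \ref{typeII} with $K_0=1$, $X'=X/e^2$ and bounded coefficients. The M\"obius inversion and the dyadic decomposition each cost a factor $\cL$. Hence each $\ell$ contributes $O(|c_e(\ell)|\cL^5X/e^2)$, and the claim follows. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{s4}

Take $q=8N$. Every square-free integer is uniquely $d_0d^*$, where $d_0$ is a square-free divisor of $q$ of either sign, and $d>0$ is square-free and coprime to $q$. The curves $E_{d_0}$ have good reduction outside $q$, and have the same $j$-invariant and the same $2$-division field as $E$. So it suffices to treat each of them and each class $a_0$ separately, and we rename $E_{d_0}$ as $E$. Both root numbers occur, since $-N$ is not a square.

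We recall the standard description of the factors in $S(E_{d^*})$ for $d\in\cD$ (see \cite{De,DR}). The period $\Omega(E_{d^*})$ is a constant multiple of $d^{-1/2}$. The torsion subgroup is $E(\Q)[2]$ for all large $d$. For $p\mid q$ the curve $E_{d^*}/\Q_p$ is independent of $d$, and for $p\mid d$ we have $c_p(E_{d^*})=1/\alpha(p)$. Hence there is a constant $c_0>0$ such that
\[
 S(E_{d^*})=c_0\sqrt d\,\alpha(d)L(d)
\]
for all large $d\in\cD$ of analytic rank $r$. For the other $d\in\cD$ the right hand side vanishes. Since $L(d)\ge0$, we may approximate $\sqrt x\,1_{(1,2]}(x)$ from above and below by admissible functions $\Phi$ in Theorem \ref{thm3}. Summing over dyadic ranges, we get
\[
 \sum_{d\in\cD,\ d\le X}\sqrt d\,\alpha(d)L(d)\sim\tfrac23cX^{3/2}(\log X)^{r+a_E-1}\qquad\text{if }\kappa_E<r+\delta .
\]
For $r=0$ we get this order of magnitude for every $E$. As $\kappa_E<1$ always, Theorem \ref{thm2} follows.

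Now let $E$ be as in Theorem \ref{thm1}. From the list of rational CM invariants, $j(E)\le0$. The discriminant of $E$ has the sign of $j(E)-1728$, so it is not a square, and the Galois group of $\Q(E[2])$ is $S_3$. Thus $\alpha/2$ takes the values $\frac18,\frac14,\frac12$ with densities $\frac16,\frac12,\frac13$. This gives $a_E=5/8$ and
\[
 \kappa_E=\frac{11}{16}-\frac{23}{48}\log2=0.3553\ldots<0.3633\ldots=1-\frac2\pi=\delta .
\]
So the asymptotic formula holds for $r=0$. Finally, by \cite{BF} we have $S(A)=|\Sha(A)|$ for every CM curve $A/\Q$ with $L(A,1)\ne0$. This proves Theorem \ref{thm1}. \qed

\section{Proof of Theorem \ref{thm4}}\label{s5}

Fix $\eta>0$ and let $0<\vartheta\le1-\eta$. We show that the theorem holds for $\vartheta$ if $\vartheta\le\eta^2$, and that otherwise it follows from the theorem for $\vartheta'=\vartheta-\eta^2/2$. Finitely many such steps prove it for every $\vartheta$.

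Put $\vartheta''=\vartheta-\eta^2$. Choose $\theta>0$ so small that
\begin{equation}\label{kappa}
 \kappa:=1-\vartheta-5\theta>0\qquad\text{and}\qquad1-\kappa/\vartheta<\vartheta''.
\end{equation}
This is possible because $1-(1-\vartheta)/\vartheta=\vartheta-(1-\vartheta)^2/\vartheta$. We may assume that $K$ is large and that $(a_d)$ is supported on one class modulo $4$.

The plan is as follows. After inserting a sieve and dualizing, the small primes give bilinear forms whose norms we compute almost exactly. The induction hypothesis is applied only to the large primes.

\subsection{The sieve weights}

For a large constant $u_0\ge1/\kappa$ and $l\ge0$, put
\[
 u_l=2^lu_0,\qquad z_l=K^{1/u_l},\qquad r_l=2\lceil u_l/(\log u_l)^2\rceil.
\]
For $l\ge1$ let $I_l$ be the set of odd primes in $(z_l,z_{l-1}]$, and let $\omega_l(n)$ count the prime factors of $n$ in $I_l$. We only consider those $l$ with $I_l\neq\emptyset$. We have $\sum_{p\in I_l}1/p\ll1$. Take $u_0$ so large that $\prod_{l\ge1}z_{l-1}^{r_l}\le K^\theta$. We may assume $y\le z_0$.

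We use the Brun--Hooley sieve \cite{Ho}. Let $\mathcal V$ be the set of odd square-free $v$ with $P^+(v)\le y$ and $\omega_l(v)\le r_l$ for all $l$. Every such $v$ is at most $K^\theta$. Put
\[
 \nu(k)=\sum_{v\in\mathcal V,\ v\mid k}\mu(v)=\prod_{l\ge1}\nu_l(k),
\]
where $\nu_l$ is the part with $v$ composed of primes in $I_l$. Each $\nu_l$ is nonnegative because $r_l$ is even, and $\nu(k)=1$ if $P^-(k)>y$. If the conditions $p\mid k$ are replaced by independent events of probabilities $\varpi_p\ll1/p$, the Bonferroni inequalities give
\begin{equation}\label{bonf}
 \mathbb E\,\nu_l\le\exp\Big(-\sum_{p\in I_l,\ p\le y}\varpi_p+O(2^{-r_l})\Big).
\end{equation}

As a test function we take Riemann's function
\[
 W(x)=\sum_{n\ge1}(2\pi^2n^4x^2-3\pi n^2x)\exp(-\pi n^2x).
\]
It is positive and decays rapidly at $0$ and at $\infty$. Its Mellin transform is $w(2w-1)\pi^{-w}\Gamma(w)\zeta(2w)$, and the factor $\zeta(2w)$ will cancel the denominator coming from the square-free condition. It suffices to bound
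\[
 \sumf_k\nu(k)W(k/K)|A(k)|^2=\sum_{d,d'}a_d\overline{a_{d'}}\sumf_k\nu(k)\leg k{dd'}W(k/K).
\]
By \eqref{bonf}, the terms $d=d'$ give at most $\|a\|^2\sum_k\nu(k)W(k/K)\ll\|a\|^2K/\log y$.

\subsection{The dual sum}

For $0<\Re w<1$ and square-free $j$, define multiplicative functions on odd square-free integers by
\[
 \rho(p)=\frac1{1-p^{-2w}},\qquad\xi(p)=\rho(p)\frac{p^{1-w}-p^{w-1}}{\sqrt p},
\]
\[
 \pi_j(p)=\begin{cases}\rho(p)(p^{-1}-p^{-2w}),&p\nmid j,\\ \rho(p)(1-p^{-1})p^{1-2w},&p\mid j,\end{cases}
 \qquad\sigma_j(p)=1-\pi_j(p)-\xi(p)^2\leg jp^2.
\]
Let $\mathfrak m_p$ be the complex measure on $\{0,1,-1\}$ with
\[
 \mathfrak m_p(0)=\pi_j(p),\qquad\mathfrak m_p(\pm1)=\frac12\Big(1-\pi_j(p)\pm\xi(p)\leg jp\Big).
\]
It has total mass $1$, mean $\xi(p)(\frac jp)$ and variance $\sigma_j(p)$. Let $\mathbf E_{j,w}$ be integration against the product of these measures, with coordinates $x_p$. Put $x(d)=\prod_{p\mid d}x_p$, and let $1_v$ be the indicator function of the condition that $x_p=0$ for all $p\mid v$. Then
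\begin{equation}\label{var}
 \mathbf E_{j,w}[1_vx(d)x(d')]=1_{(v,dd')=1}\pi_j(v)\sum_{e\mid(d,d')}\sigma_j(e)\xi\Big(\frac de\Big)\xi\Big(\frac{d'}e\Big)\leg j{dd'/e^2}.
\end{equation}

\begin{lemma}\label{dual}
Let $v,d,d'$ be odd and square-free, with $d\ne d'$ and $d\equiv d'\pmod4$. For small $\eps>0$,
\[
 \sumf_{v\mid k}\leg k{dd'}W\Big(\frac kK\Big)=\frac1{2\pi i}\int_{(\eps)}G(w)K^w\sumf_jj^{w-1}\mathbf E_{j,w}[1_vx(d)x(d')]\dd w,
\]
where
\[
 G(w)=\pi^{-1/2}w(2w-1)\zeta(2-2w)\frac{\Gamma(w)\Gamma(\frac{1-w}2)}{\Gamma(\frac w2)}.
\]
If $v,d,d'\le K$, the sum over $j$ may be truncated at $K^{C_1}$ with an error $O(K^{-3})$, where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Both sides vanish unless $(v,dd')=1$. Let $e=(d,d')$ and $m=dd'/e^2$. Then $\chi=(\frac\cdot m)$ is an even primitive character with $m>1$. The Dirichlet series of the left hand side is
\[
 \frac{L(w,\chi)}{\zeta(2w)}R(w),\qquad R(w)=\rho(m)\prod_{p\mid e}\frac1{1+\chi(p)p^{-w}}\prod_{p\mid v}\frac{\chi(p)p^{-w}}{1+\chi(p)p^{-w}}.
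\]
Apply Mellin inversion, move the line to $\Re w=\eps$, and use the functional equation of $L(w,\chi)$. The integrand becomes
\[
 G(w)K^w\,m^{1/2-w}\frac{L(1-w,\chi)}{\zeta(2-2w)}R(w).
\]
We identify this with the sum over $j$ by comparing Euler factors. At $p\mid m$ we use $\xi(p)=\rho(p)p^{1/2-w}(1-p^{2w-2})$. At $p\mid ve$ we use
\[
 \pi_1(p)+\chi(p)p^{w-1}\pi_p(p)=\big(1+\chi(p)p^{w-1}\big)\frac{\chi(p)p^{-w}}{1+\chi(p)p^{-w}} .
\]
The coefficient of $j^{w-1}$ is $\mu^2(j)\chi(j)$ times a function of $(j,ve)$. So its partial sums up to $J$ are $\ll(vdd')^{O(1)}\sqrt J$. This justifies the convergence and the truncation.
\end{proof}

The function $G$ is holomorphic for $0<\Re w<1$. For $\eps\le\Re w<1$ and $t=\Im w$ it satisfies $G(w)\ll\exp(-3|t|/2)/|w-1|$.

On $\Re w=\eps$ we have $\mathbf E_{j,w}[1_vx(d)^2]\ll K^\eps(j,vd)$. Hence we may add the terms $d=d'$ to the truncated dual sum at a cost $K^{\theta+O(\eps)}\|a\|^2$. By \eqref{var}, it remains to bound
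\begin{multline}\label{Sigma}
 \int_{(\eps)}G(w)K^w\sumf_{j\le K^{C_1}}j^{w-1}\sum_{v\in\mathcal V}\mu(v)\pi_j(v)\\
 \times\sum_{\substack{e,d_1,d_2\\(ed_1d_2,v)=1}}\sigma_j(e)a_{ed_1}\overline{a_{ed_2}}\,\xi(d_1)\xi(d_2)\leg j{d_1d_2}\dd w.
\end{multline}

Define the \emph{level} $i$ of a term to be the largest $l\ge1$ such that $\max(\omega_l(d_1),\omega_l(d_2))>r_l$, or $0$ if there is no such $l$. The indicator function of level $i$ is a sum of at most two products of a condition on $d_1$ and a condition on $d_2$. For $i\ge1$ these correspond to the cases $\omega_i(d_1)>r_i$ and $\omega_i(d_1)\le r_i<\omega_i(d_2)$.

At level $i$ we factor each odd square-free integer as $n=n^-n^+$, with $P^+(n^-)\le z_i<P^-(n^+)$. Then $d_1^-,d_2^-\le K^\theta$. For $n=d_1^+$ and $n=d_2^+$ we insert the expansion
\begin{equation}\label{xi}
 \xi(n)=\frac{\rho(n)}{\sqrt n}\sum_{bc=n}\mu(c)\Big(\frac bc\Big)^{1-w}.
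\end{equation}
Define the integer $h$ by $b/c\sim2^h$, and let $h_1,h_2$ be its values for $d_1^+,d_2^+$. We call $j$ \emph{small} if $j\le2^{\min(h_1,h_2)}K^{-\kappa}$, and \emph{large} otherwise.

\subsection{The contribution of large $j$}

We stay on $\Re w=\eps$. Fix $i,v,e$, a range $j\sim J$, and $h_1\le h_2$, the other case being symmetric. Put $H_s=K^\theta2^{h_s+1}$ for $s=1,2$. Then
\[
 H_1\le H_2\ll K^{\theta+\vartheta}/e,\qquad H_1\ll K^{\theta+\kappa}J.
\]
The coefficient of $a_{ed_s}$ is $\ll K^{O(\eps)}d_s^{-1/2}\min(H_s,d_s)$, because $d_s^-b/c\le\min(H_s,d_s)$. Also $\pi_j(v)\sigma_j(e)\ll K^\eps ve$. By Cauchy's inequality and Lemma \ref{hb}, these terms contribute
\[
 \ll K^{O(\eps)}\frac{ve}J\big((JH_1+H_1^2)(JH_2+H_2^2)\big)^{1/2}\sum_{e\mid d}|a_d|^2
 \ll K^{\theta+\kappa+O(\eps)}veH_2\sum_{e\mid d}|a_d|^2,
\]
as one sees by considering $H_2\le J$ and $H_2>J$ separately. Summing over all parameters, we obtain
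\[
 K^{4\theta+\kappa+\vartheta+O(\eps)}\|a\|^2=K^{1-\theta+O(\eps)}\|a\|^2,
\]
which is acceptable for small $\eps$.

\subsection{The bilinear forms at the small primes}

For the terms with small $j$ we move the line to $w=1-1/\log K+it$. Let $Q_l$ be the bilinear form
\[
 Q_l(f,f')=\mathbf E_{j,w}\Big[\nu_l\sum_nf_nx(n)\sum_{n}f'_{n}x(n)\Big]
\]
on sequences indexed by the square-free $n\le K$ composed of primes in $I_l$. In $\nu_l$ the condition $v\mid k$ is now read as $1_v$. Expand $Q_l$ by \eqref{var}, and let $Q_l^*$ be the part in which both arguments of $\xi$ have at most $r_l$ prime factors. Norms of bilinear forms are taken with respect to $\ell^2$.

\begin{lemma}\label{norm}
For every level $i$ and every square-free $j\le K^{C_1}$,
\[
 |G(w)|\prod_{l>i}\|Q_l^*\|\ll\exp(-|t|)\,u_i\,\frac{\log K}{\log y}(\log\log K)^{O(1)}.
\]
\end{lemma}

\begin{proof}
We start with an elementary inequality. Let $\phi$ be multiplicative with $\sum_{p\in I_l}|\phi(p)|^2\le S^2$, and put $(\mathcal A_mf)_e=\sum_{\omega(n)=m}f_{en}\phi(n)$. Our indices have at most $u=\min(u_l,z_l^2)$ prime factors. So Cauchy's inequality gives
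\begin{equation}\label{ann}
 \|\mathcal A_m\|\le\Big(\binom{\lfloor u\rfloor}m\frac{S^{2m}}{m!}\Big)^{1/2}\le\frac{(S\sqrt u)^m}{m!}.
\end{equation}

Next we examine the measures. For $p\le K$ put $\ell_p=\log p/\log K$. On our line,
\[
 \xi(p)=p^{-1/2}\big(-2i\sin(t\log p)+O(\ell_p+p^{-2})\big).
\]
If $p\nmid j$, then $\pi_j(p)=p^{-1}+O(p^{-2})$. Hence $|\mathfrak m_p|$ has total mass
\[
 T_p=1+\frac{2\sin^2(t\log p)}p+O\Big(\frac1{p^{3/2}}+\frac{\ell_p}p\Big).
\]
Under the probability measure $|\mathfrak m_p|/T_p$, the point $0$ has probability $\varpi_p=p^{-1}+O(p^{-2})$. The mean $\phi(p)$ of $x_p$, conditional on $x_p\ne0$, is $O(\ell_pp^{-1/2}+p^{-2})$, since
\[
 |\mathfrak m_p(1)|^2-|\mathfrak m_p(-1)|^2=\pm\Re\big((1-\pi_j(p))\overline{\xi(p)}\big).
\]
If $p\mid j$, then $T_p=1+O(1/p)$, $\varpi_p\ll1/p$ and $\phi(p)=0$.

Let $\mathbb E$ refer to the product of these probability measures over $I_l$. We condition on the set of $p$ with $x_p=0$, which determines $\nu_l$, and discard the indices divisible by such primes. The conditional mean of $|\sum f_nx(n)|^2$ is then
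\[
 \sum_e\prod_{p\mid e}(1-\phi(p)^2)\Big|\sum_m(\mathcal A_mf)_e\Big|^2\le\exp(2S\sqrt u)\|f\|^2
\]
by \eqref{ann}. Here $S\ll u_l^{-1}+z_l^{-3/2}$, so that $S\sqrt u\ll u_l^{-1/2}+z_l^{-1/2}$. Since $\nu_l\ge0$, Cauchy's inequality gives $\|Q_l\|\le\exp(2S\sqrt u)\,\mathbb E\nu_l\prod_{p\in I_l}T_p$. By \eqref{bonf} we obtain
\begin{equation}\label{Ql}
 \|Q_l\|\le\exp\Big(\sum_{p\in I_l}\frac{2\sin^2(t\log p)-1_{p\le y}}p+O(\epsilon_l)\Big),
\end{equation}
where
\[
 \epsilon_l=u_l^{-1/2}+z_l^{-1/2}+\sum_{p\in I_l}\Big(\frac1{p^{3/2}}+\frac{\ell_p+1_{p\mid j}}p\Big).
\]

To pass to $Q_l^*$, apply \eqref{ann} with $\phi(p)=\xi(p)(\frac jp)$, for which $S\ll1$. For $v$ and $e$ composed of primes in $I_l$ we have $\sum_v|\pi_j(v)|\ll1$ and $\sigma_j(e)\ll1$. Therefore
\[
 \|Q_l-Q_l^*\|\ll2^{-r_l}\exp(O(\sqrt{u_l}))\ll u_l^{-1/2}.
\]
The sum over $p$ in \eqref{Ql} is bounded, so \eqref{Ql} also holds for $Q_l^*$.

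Finally we multiply over $l>i$. We have $\sum_l\epsilon_l\ll\log\log\log K$ and $\exp(-\sum_{p\le\min(y,z_i)}1/p)\ll u_i/\log y$. Moreover
\[
 \exp\Big(\sum_{p\le K}\frac{2\sin^2(t\log p)}p\Big)\asymp\frac{\log K}{|\zeta(1+\frac1{\log K}+2it)|}\ll|w-1|\log K .
\]
Together with the bound for $G$, this proves the lemma.
\end{proof}

\subsection{The contribution of small $j$}

Fix the level $i$ and one of the products of conditions describing it. For fixed $j,w,v^+,e^+$, the sum in \eqref{Sigma} over $v^-,e^-,d_1,d_2$ is the value of $\bigotimes_{l>i}Q_l^*$ at two sequences $\mathcal Y,\mathcal Y'$. These are indexed by $n$ with $P^+(n)\le z_i$, and
\[
 \mathcal Y_n=\sum_{h:\ j\le2^hK^{-\kappa}}\ \sum_{b/c\sim2^h}a_{ne^+bc}\frac{\rho(bc)\mu(c)}{\sqrt{bc}}\Big(\frac bc\Big)^{1-w}\leg j{bc}.
\]
Here $P^-(bc)>z_i$ and $(bc,v^+)=1$, and there may be a condition on $\omega_i(bc)$. The sequence $\mathcal Y'$ has the same shape, with $\overline a$ in place of $a$. If $i\ge1$, then $\omega(bc)>r_i$ in one of the two.

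On our line $\pi_j(p)\ll1/p$ and $\sigma_j(p)=1+O(1/p)$. So the sum over $v^+$ costs a factor $u_i^{O(1)}$, and $\sigma_j(e^+)\ll(\log\log K)^{O(1)}$. By Lemma \ref{norm} and Cauchy's inequality, level $i$ contributes
\begin{equation}\label{level}
 \ll\frac{K\log K}{\log y}(\log\log K)^{O(1)}u_i^{O(1)}\max_{v^+}\,(\mathcal N\mathcal N')^{1/2},
\end{equation}
where
\[
 \mathcal N=\int_{-\infty}^\infty\exp(-|t|)\sumf_j\sum_{e^+,n}|\mathcal Y_n|^2\dd t
\]
and $\mathcal N'$ is defined likewise.

We make two reductions in $\mathcal N$. First, write $\rho(bc)=\sum_{g\mid(bc)^\infty}g^{-2w}$. By Minkowski's inequality we may, at a bounded cost, replace $\rho(bc)$ by a condition $g\mid(bc)^\infty$ with $g$ fixed. Second, majorize $\exp(-|t|)$ by a fixed integrable function whose Fourier transform has compact support. Two values of $h$ are then orthogonal unless they differ by $O(1)$. So we may move the sum over $h$ outside the square, again at a bounded cost.

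Now fix $h,t,e^+,n$, and put $B=(\log u_i)^3$. We have $(b/c)^{1-w}\ll1$. By duality, the sum over $j$ is
\begin{equation}\label{afterdual}
 \ll\Delta\sum_{b/c\sim2^h}|a_{ne^+bc}|^2B^{-\omega(bc)},
\end{equation}
provided that for all complex $(\beta_j)$ we have
\[
 \sumf_{\substack{c\le K^\vartheta2^{-h}\\P^-(c)>z_i}}\ \sumf_{\substack{b\sim2^hc\\P^-(b)>z_i}}\frac{B^{\omega(b)+\omega(c)}}{bc}
 \Big|\sumf_{j\le2^hK^{-\kappa}}\beta_j\leg j{bc}\Big|^2\le\Delta\|\beta\|^2,
\]
where $b$ and $c$ are odd.

There are no terms unless $K^\kappa\le2^h\le K^\vartheta$. If $\vartheta\le\eta^2$, then $\kappa>\vartheta$ by \eqref{kappa}, and the proof is already complete. Otherwise \eqref{kappa} gives
\[
 j\le2^hK^{-\kappa}\le(2^h)^{1-\kappa/\vartheta}\le(2^hc)^{\vartheta''}.
\]
Split $j$ according to its parity and the class of its odd part modulo $4$, and use quadratic reciprocity. By the induction hypothesis we may then apply Lemma \ref{weights} to the sum over $b$, with $z=\max(2,z_i)$. The sum of $B^{\omega(c)}/c$ is $u_i^{O(B)}$. So we may take
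\[
 \Delta\ll\frac{(\log\log K)^{O(1)}}{\log K}\exp\big((\log u_i)^{O(1)}\big).
\]

We sum \eqref{afterdual} over $h,e^+,n$. A given $d$ then occurs once for each factorization $d^+=e^+bc$. Since $\omega(d^+)\le u_i$,
\[
 \sum_{d^+=e^+bc}B^{-\omega(bc)}\le\Big(1+\frac2B\Big)^{u_i},\qquad
 \sum_{\substack{d^+=e^+bc\\\omega(bc)>r_i}}B^{-\omega(bc)}\le2^{-r_i}\Big(1+\frac4B\Big)^{u_i}.
\]
Hence \eqref{level} is
\[
 \ll\frac{K(\log\log K)^{O(1)}}{\log y}\|a\|^2\,2^{-r_i/2}\exp\Big(\frac{3u_i}{(\log u_i)^3}+(\log u_i)^{O(1)}\Big).
\]
This includes the case $i=0$, as $r_0$ is a constant. Since $r_i\ge2u_i/(\log u_i)^2$, the sum over $i$ converges. Theorem \ref{thm4} follows. \qed

\end{document}
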